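\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\MM{\mathbb{M}}
\def\K{\mathsf{K}}
\def\dl{\boldsymbol{\delta}}
\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\cb}{cb}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}

\title[Elekes--Szab\'o without general position]{The Elekes--Szab\'o theorem without general position and applications to orchard problems in all dimensions}
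\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Elekes--Szab\'o theorem for complex varieties of any dimension with no general position assumption. Nearly extremal configurations come from actions of nilpotent algebraic groups, as Bays, Dobrowolski and Zou predicted. The proof also gives a Szemer\'edi--Trotter theorem for families of algebraic correspondences, in which no ambient group is assumed. As an application we solve the coarse orchard problem on every complex projective variety, and in particular on every surface in $\PP^3(\CC)$.
\end{abstract}
\maketitle

\section{Introduction}

The Elekes--Szab\'o theorem describes the algebraic relations that hold unusually often on a Cartesian product. In its simplest form~\cite{ES} it concerns an irreducible surface $R\subseteq\CC^3$ whose equation involves all three variables. If $A_1,A_2,A_3\subseteq\CC$ have size $n$, then $R$ trivially contains $O(n^2)$ points of $A_1\times A_2\times A_3$. The theorem improves this to $O(n^{2-\eta})$, unless a finite-to-finite change of each coordinate turns $R$ into the group law of a one-dimensional algebraic group. See \cite{RSZ,SZ} for explicit exponents.

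In many geometric problems the three variables range over varieties of higher dimension. There the following is known.

\begin{theorem}[Elekes--Szab\'o \cite{ES}, Bays--Breuillard \cite{BB}]\label{thm: old}
Let $R\subseteq X_1\times X_2\times X_3$ be an irreducible complex variety whose projections to the products $X_i\times X_j$ are dominant and generically finite. Suppose that for every $\tau$ there are arbitrarily large $n$ and sets $A_i\subseteq X_i$ of size $n$ such that
\begin{enumerate}
\item $|A_i\cap W|\leq n^{1/\tau}$ for every proper subvariety $W\subset X_i$ of degree at most $\tau$;
\item $|R\cap(A_1\times A_2\times A_3)|\geq n^{2-1/\tau}$.
\end{enumerate}
Then, up to a finite-to-finite change of each coordinate, $R$ is the graph of addition in a commutative algebraic group.
\end{theorem}

The general position condition (1) is severe, since even a square grid in the plane violates it. Without it the conclusion is false.

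\begin{example}[{\cite[Section 4]{BB}}]
For $s,x\in\CC^2$ let $y=(x_1+s_1,\ x_2+s_2+s_1^2x_1^2)$. If $s$ and $x$ lie in the grid $[m]\times[m^4]$, then $y$ lies in $[2m]\times[3m^4]$, so there is no power saving. This relation is not a group law in any coordinates. However, the maps $x\mapsto y$ belong to the four-dimensional nilpotent group of maps $(x_1,x_2)\mapsto(x_1+t,x_2+f(x_1))$ with $\deg f\leq2$. \hfill$\bowtie$
\end{example}

Bays, Dobrowolski and Zou call the removal of (1) the \emph{higher-dimensional Elekes--Szab\'o problem}. They predicted that actions of nilpotent algebraic groups account for all examples \cite[Section 1.2.2]{BDZ}; see also \cite[Question 7.5]{BZ}. This has been confirmed when $R$ is the law of an algebraic group~\cite{BDZgroups} or comes from an algebraic group action \cite[Theorem A.4]{BDZ}. For linear groups, Jing and Zou~\cite{JZ} proved an effective version in all characteristics, their group-action Szemer\'edi--Trotter theorem, which extends work of Bourgain~\cite{Bourgain}. The prediction is also known when one of the sets is in general position~\cite{BZ}, for polynomial automorphisms of $\CC^2$~\cite{BZaut}, and for collinearity on cubic surfaces with smooth components~\cite{BDZ}.

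We prove it in general. Let $R$ be an irreducible subvariety of a product of three affine spaces over an algebraically closed field $k$ of characteristic $0$, and let $S,X,Y$ be the closures of its projections. We call $R$ a \emph{family of correspondences} if its projections to $S\times X$ and $S\times Y$ are dominant and generically finite. The family is \emph{transitive} if its projection to $X\times Y$ is dominant.

Let $(s,x,y)$ be a generic point of $R$ over $k$. We call the family \emph{homogeneous} if there are a connected algebraic group $G$ acting faithfully and transitively on a variety $Z$, all over $k$, a point $g\in G$ and a generic point $z\in Z$, such that
\begin{equation}\label{eq: homogeneous}
g\text{ is algebraic over }k(s),\qquad \overline{k(z)}=\overline{k(x)},\qquad \overline{k(gz)}=\overline{k(y)}.
\end{equation}
It is \emph{nilpotent} if $G$ can be taken nilpotent. Thus a nilpotent family is one that reads $y=g(s)\cdot x$ after finite-to-finite changes of coordinates on $X$ and $Y$, where $g$ is an algebraic function with values in a nilpotent group.

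Our first theorem makes no assumption on the position of the sets.

\begin{theorem}\label{thm: ES}
For all $d\in\NN$ and $\varepsilon>0$ there are $\eta>0$ and $D,n_0\in\NN$ with the following property. Let $V\subseteq(\CC^d)^3$ be a Boolean combination of at most $d$ hypersurfaces of degree at most $d$, whose three projections to $(\CC^d)^2$ have finite fibres. Let $n\geq n_0$, and let $A_1,A_2,A_3\subseteq\CC^d$ be sets of size at most $n$ with
\[
|V\cap(A_1\times A_2\times A_3)|\geq n^{2-\eta}.
\]
Then at least $n^{2-\varepsilon}$ of these triples lie on an irreducible variety $R\subseteq\overline V$ of degree at most $D$ which is a transitive nilpotent family of correspondences, whichever of the three factors is taken as the parameter.
\end{theorem}

The second allows the set of parameters to be much smaller than the other two sets. For a transitive family $R$, let $R^\circ$ be the dense open set of points at which $R,S,X,Y$ are smooth and the projections to $S\times X$, $S\times Y$ and $X\times Y$ are submersions.

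\begin{theorem}\label{thm: ST}
For all $d\in\NN$ and $\varepsilon>0$ there are $\eta>0$ and $D,n_0\in\NN$ with the following property. Let $R\subseteq S\times X\times Y\subseteq(\CC^d)^3$ be a transitive family of correspondences of degree at most $d$ which is not nilpotent. Let $n\geq n_0$, and suppose that $T\subseteq S$, $A\subseteq X$ and $B\subseteq Y$ satisfy
\begin{enumerate}
\item $|A|,|B|\leq n$ and $|T|\leq n^{1/\varepsilon}$;
\item $|T\cap W|\leq n^{-\varepsilon}|T|$ for every proper subvariety $W\subset S$ of degree at most $D$.
\end{enumerate}
Then $|R^\circ\cap(T\times A\times B)|\leq n^{1-\eta}|T|$.
\end{theorem}

This bound has the same shape as those of \cite{Bourgain,JZ}, but no group is given in advance. It applies, for instance, to families of Cremona transformations in any dimension. The class of groups cannot be reduced, because the law of every connected nilpotent complex algebraic group fails to have a power saving under a non-concentration condition of this kind~\cite{BDZgroups}.

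The main task is to show that all composites of members of the family depend on a bounded number of parameters. In general position this follows from incidence bounds. Those bounds do not apply here, since two composites may agree on a subvariety containing a power of the number of points. We instead evaluate a composite on a cube of $2^j$ points, built by repeatedly moving a point to a nearby one. Each doubling multiplies the logarithm of the number of possible value patterns by at most $2-c$, where $c>0$ \emph{does not depend on the degree of the composite} (Theorem~\ref{thm: doubling}). So for a bounded $j$ the values on the cube are algebraically dependent, and a differential argument turns this into a bound on the number of parameters (Theorem~\ref{thm: bounded}). From there we follow the route of \cite{ES,Hrushovski,BB,BZ} through the group configuration theorem.

The proof uses the order on $\RR$ and an ultraproduct, so it is confined to characteristic $0$ and gives no value for $\eta$. In view of \cite{JZ} and of Lewko's Szemer\'edi--Trotter theorem over arbitrary fields~\cite{Lewko}, it is natural to ask for an analogue for small sets in positive characteristic. We do not prove one.
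\medskip

\noindent{\bf Applications.} The orchard problem asks how many lines can pass through three points of an $n$-point set; for the real plane see Green and Tao~\cite{GT}. Its coarse form asks which varieties carry sets with nearly $n^2$ collinear triples. Among plane curves other than lines, only cubics do \cite{EScubic,RSZ}. The case of surfaces in $\PP^3(\CC)$ was posed in \cite[Question 1.2]{BDZ} and settled there for cubic surfaces with smooth components. Effective bounds for reducible cubic surfaces were then given in \cite{JZ}. We treat every degree and every dimension.

A \emph{pencil triple} is a union of three distinct linear spaces of some dimension $m\geq2$ which contain a common $\PP^{m-1}$ and lie in a common $\PP^{m+1}$. A triple of points of an algebraic set $V$ is \emph{proper} if the points are distinct and lie on a line which is not contained in $V$.

\begin{theorem}\label{thm: orchard}
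For all $d\in\NN$ and $\varepsilon>0$ there are $\eta>0$ and $n_0\in\NN$ with the following property. Let $V\subseteq\PP^d(\CC)$ be defined by polynomials of degree at most $d$. Let $n\geq n_0$, and let $A_1,A_2,A_3\subseteq V$ have size at most $n$. Suppose that $A_1\times A_2\times A_3$ contains at least $n^{2-\eta}$ proper triples. Then $V$ contains a plane cubic curve (possibly reducible) or a pencil triple on which at least $n^{2-\varepsilon}$ of them lie.
\end{theorem}

Both alternatives occur. Cubic curves give the classical examples, and the grid $\{-1,0,1\}\times[t]^m$ has quadratically many proper triples on a pencil triple. For surfaces we obtain the answer to \cite[Question 1.2]{BDZ}.

\begin{corollary}\label{cor: surfaces}
For all $d\in\NN$ and $\varepsilon>0$ there are $\eta>0$ and $n_0\in\NN$ with the following property. Let $V\subseteq\PP^3(\CC)$ be a surface of degree at most $d$, possibly singular or reducible, which does not contain three planes through a common line. Let $A\subseteq V$ have size $n\geq n_0$. If at least $n^{2-\eta}$ lines contain three or more points of $A$, then at least $n^{2-\varepsilon}$ of these lines lie in one plane.
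\end{corollary}

\noindent{\bf Organization of the paper.} Section 2 sets up coarse dimension and proves the doubling inequality. Theorems~\ref{thm: ES} and~\ref{thm: ST} are proved in Section 3, and the orchard results in Section 4. The appendix proves the known case of group actions in the form that we use.

\section{A doubling inequality for nearby points}

\subsection{Notation and Preliminaries}
We count with Hrushovski's coarse dimension~\cite{Hrushovski}. Consider the ordered field $\RR$ together with all hereditarily finite sets built from real numbers, with the membership relation and the cardinality function. Let $\MM$ be an ultrapower of this structure along a nonprincipal ultrafilter on $\NN$. The sets in $\MM$ are ultraproducts of finite sets. We call them \emph{pseudofinite}, and they may be used as parameters. Let $\K$ be the corresponding ultrapower of $\CC=\RR^2$.

Fix a nonstandard integer $N$. We work over a countable set of constants, the \emph{base}, which contains $N$ and an algebraically closed field $k\subseteq\K$. All parameter sets are countable. We write $a\equiv_Cb$ if $\tp(a/C)=\tp(b/C)$, and omit $C$ when it is empty. For a pseudofinite set $P$, let $\dl(P)$ be the standard part of $\log_N|P|$. For a point $a$ put
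\[
\dl(a/C)=\inf\{\dl(P): a\in P,\ P\text{ pseudofinite and definable over }C\}.
\]
Cardinalities are definable in $\MM$, so $\dl$ is continuous in the sense of \cite{Hrushovski}, and the following holds \cite[Lemma 2.1 and Fact 2.2]{BDZ}, \cite[Section 2.2]{BZ}.

\begin{fact}\label{fact: delta}
Let $C\subseteq C'$, and suppose that $\dl(a/C)$ and $\dl(b/C)$ are finite.
\begin{enumerate}
\item $\dl(a/C)$ depends only on the type of $(a,C)$. It vanishes if $a$ lies in a finite set definable over $C$, and $\dl(a/C')\leq\dl(a/C)$.
\item $\dl(a,b/C)=\dl(a/Cb)+\dl(b/C)$.
\item There is $a'\equiv_Ca$ with $\dl(a'/C')=\dl(a/C)$. Every nonempty pseudofinite set $P$ definable over $C$ has an element $p$ with $\dl(p/C)=\dl(P)$.
\item $\dl(a/C)$ is the maximum of $\dl(P)$ over all pseudofinite sets $P$ of realisations of $\tp(a/C)$.
\end{enumerate}
\end{fact}

From now on a \emph{tuple} is a finite tuple $a$ from $\K$ with $\dl(a)<\infty$. Points of varieties over $k$ are regarded as tuples by means of affine charts. We write $a\ind_Cb$, and say that $a$ and $b$ are \emph{independent} over $C$, if $\dl(a/Cb)=\dl(a/C)$. By additivity this relation is symmetric.

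For $B\subseteq\K$, let $\acl(B)$ be the algebraic closure of $k(B)$ in $\K$. Let $\loc(a/B)$ be the irreducible variety with generic point $a$ over $\acl(B)$, and let $\trd(a/B)$ be its dimension. We write $\cb(a/B)$ for a finite tuple generating its field of definition over $k$, and $a\sim_Bb$ if $\acl(B,a)=\acl(B,b)$. Algebraic independence is over $k$ unless stated otherwise. If $k\subseteq F'\subseteq F$ are algebraically closed, then $\trd(a/F')=\trd(a/F)$ if and only if $\cb(a/F)$ lies in $F'$.

We twice use the following remark. If a subspace of $F^n$ is stable under a derivation $\partial$ of a field $F$, then $\partial$ kills its reduced echelon basis, because the derivative of a basis vector vanishes in every pivot position.

\subsection{Weak general position}
For tuples $a,b$ put
\[
I(a;b)=\dl(a)-\dl(a/b),\qquad I^0(a;b)=\trd(a)-\trd(a/b).
\]
Both quantities are symmetric. Following \cite{BDZ}, we say that $a$ is in \emph{weak general position} (wgp) if $I(a;b)=0$ implies $I^0(a;b)=0$ for all tuples $b$. For $\kappa>0$ we call $a$ \emph{$\kappa$-spread} if $I(a;b)\geq\kappa I^0(a;b)$ for all tuples $b$. Part (1) of the next lemma is from \cite{Hrushovski,BDZ}.

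\begin{lemma}\label{lem: spread}
Let $a$ be a tuple.
\begin{enumerate}
\item There is a tuple $b\ind a$ such that $a$ is wgp once $k$ is replaced by $\acl(b)$.
\item If $a$ is wgp, then it is $\kappa$-spread for some $\kappa>0$.
\item If $a$ is $\kappa$-spread, so is every tuple from $\acl(a)$. If $a\ind a'$ and both are $\kappa$-spread, so is $(a,a')$.
\item If $a$ is $\kappa$-spread, then every pseudofinite set $Q$ of realisations of $\tp(a)$ with $\dl(Q)>\dl(a)-\kappa$ is Zariski dense in $\loc(a)$ over $\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $b\ind a$ with $\trd(a/b)$ minimal.

For (2), let $j$ be the largest integer such that there are tuples $b$ with $I^0(a;b)\geq j$ and $I(a;b)$ arbitrarily small. Choose $\varepsilon>0$ such that $I(a;b)<2\varepsilon$ implies $I^0(a;b)\leq j$. Fix $b$ with $I^0(a;b)=j$ and $I(a;b)<\varepsilon$, and put $e=\cb(a/b)$. Let $b'$ be any other tuple with these two properties. Keeping its type over $a$, we may assume $b'\ind_ab$. Then
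\[
I(a;b,b')=\dl(b,b')-\dl(b,b'/a)\leq I(a;b)+I(a;b')<2\varepsilon.
\]
Hence $\loc(a/b)=\loc(a/b,b')=\loc(a/b')$. So $e\in\acl(b')$ and $I(a;e)\leq I(a;b')$. The right side can be arbitrarily small, so $I(a;e)=0$, and wgp gives $j=I^0(a;e)=0$. We may therefore take $\kappa=2\varepsilon/(1+\trd(a))$.

For (3), let $v\in\acl(a)$. Given $b$, we may assume $b\ind_va$ without changing $\tp(b/v)$. Then $I(v;b)=I(a;b)\geq\kappa I^0(a;b)\geq\kappa I^0(v;b)$. For the second statement,
\[
I(a,a';b)=I(a;b)+I(a';a,b)\geq\kappa\big(I^0(a;b)+I^0(a';a,b)\big)\geq\kappa I^0(a,a';b).
\]

For (4), the ideal of $Q$ is generated in bounded degree, and its part in bounded degree is the kernel of evaluation at finitely many points of $Q$. So the closure of $Q$ is defined over $k(b)$ for a tuple $b$. Choose $a'\in Q$ with $\dl(a'/b)\geq\dl(Q)$. Then $I(a';b)<\kappa$, so $a'$ is generic in $\loc(a)$ over $b$, and the closure of $Q$ is all of $\loc(a)$.
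\end{proof}

\subsection{The doubling inequality}
Let $p$ be an algebraic function of independent variables $a$ and $u$. The next theorem replaces $a$ by a nearby $a'$ so that the two values of $p$ share a fixed proportion of their dimension. The loss in (2) depends neither on the length of $p$ nor on the degree of the function.

\begin{theorem}\label{thm: doubling}
Let $\lambda>0$ and $0<\theta<1$. Let $C$ be a parameter set and $b$ a tuple from $C$. Let $a\in\K^d$ and $u$ be tuples with $a\ind_Cu$. Let $p$ be a tuple from $\acl(b,a,u)$ whose coordinates satisfy $\dl(p_i/C)\leq\lambda$. After replacing $(a,u,p)$ by another realisation of its type over $C$, we can find $C'\supseteq C$ and tuples $a',p'$ with $(a',u,p')\equiv_C(a,u,p)$ and
\begin{enumerate}
\item $\dl(u/C'aa')=\dl(u/C)$;
\item $\dl(a'/C'au)\geq\dl(a/C)-4d\theta\lambda$;
\item $\dl(p,p'/C')\leq(2-\theta/2)\,\dl(p/C)$.
\end{enumerate}
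\end{theorem}

We need two lemmas on finite sets. The first is a polynomial partition in the spirit of \cite{GK} which also controls the points on the zero set. Its proof uses an approximate form of Forster's isotropic position~\cite{Forster}. Signs take values in $\{-,0,+\}$.

\begin{lemma}\label{lem: partition}
Let $0<\theta<1$, and let $Z\subseteq\RR^M$ be a nonempty set on which each coordinate takes at most $\ell$ values. Put $L=(1+\log\ell)^M$. There are $O(1+\log|Z|)$ real polynomials of degree at most $M\ell^\theta$ such that each vector of their signs is taken by at most $9L|Z|^{1-\theta/2}$ points of $Z$.
\end{lemma}

\begin{proof}
Send each point to the vector of its monomials of degree at most $M\ell^\theta$, and let the \emph{rank} of a set of points be the rank of these vectors. We first show that every nonempty $Z'\subseteq Z$ has rank at least $(|Z'|/L)^\theta$.

Fix a monomial order. The ideal of $Z'$ has $|Z'|$ standard monomials $x^\alpha$. They are linearly independent on $Z'$, their set is closed under taking divisors, and $\alpha_i<\ell$ for all $i$. Since $\sum_\alpha\prod_i(\alpha_i+1)^{-1}\leq L$, one of them has $\prod_i(\alpha_i+1)\geq|Z'|/L$. The monomials $x^\beta$ with $\beta_i<(\alpha_i+1)^\theta$ for all $i$ divide this one and have degree at most $M\ell^\theta$. There are at least $(|Z'|/L)^\theta$ of them, as required.

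Let $t=\lceil|Z|^{\theta/2}\rceil$. Remove from $Z$ subsets of size $t$ and rank $t$ for as long as possible. What remains has rank less than $|Z|^{\theta/2}$, hence size at most $L|Z|^{1/2}$. Let $Z_1$ be the set of removed points and $n=|Z_1|$. We may assume $n\geq t$.

Composing with a generic linear map gives a polynomial map $F:\RR^M\to\RR^t$ of degree at most $M\ell^\theta$ which sends each removed subset to a basis. By Hadamard's inequality, $\sum_{z\in Z_1}\log|AF(z)|$ is bounded below for $A\in\mathrm{SL}_t(\RR)$. Replacing $F$ by some $AF$, we may assume that the value at the identity is within $1/20$ of the infimum. Put $u_z=F(z)/|F(z)|$. For a unit vector $e$, comparison with $A=2^{1/t}(\mathrm{Id}-\frac12ee^{\mathsf T})$ gives
\[
-\frac1{20}\leq\frac nt\log2+\frac12\sum_{z\in Z_1}\log\Big(1-\frac34\langle u_z,e\rangle^2\Big)\leq\frac nt\log2-\frac38\sum_{z\in Z_1}\langle u_z,e\rangle^2.
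\]
Hence $\sum_z\langle u_z,e\rangle^2\leq2n/t$. So for each $z$, at most $8n/t$ points $z'\in Z_1$ have $\langle u_z,u_{z'}\rangle\geq1/2$.

Any other pair makes an angle of at least $\pi/3$, so a random Gaussian linear form gives it opposite signs with probability at least $1/3$. By the union bound, some $O(1+\log n)$ linear forms separate all such pairs. Their composites with $F$ are the required polynomials, since each sign class has at most $8n/t+L|Z|^{1/2}$ points.
\end{proof}

\begin{fact}[\cite{PR}]\label{fact: signs}
The signs of $s$ real polynomials of degree at most $D$ form $O_e((sD)^e)$ distinct vectors on $\RR^e$.
\end{fact}

In the second lemma it matters that the exponent is $e$, whatever $\Phi$ and $M$ may be.

\begin{lemma}\label{lem: pullback}
Let $\Phi:\RR^e\times\RR^{e'}\to\RR^M$ be a semialgebraic function. Let $u_1,\dots,u_t\in\RR^{e'}$, and let $f_1,\dots,f_J$ be polynomials on $\RR^M$ of degree at most $D$, where $D\geq1$. Then $(\sgn f_j(\Phi(a,u_i)))_{i,j}$ takes $O_\Phi((tJD)^e)$ values as $a$ ranges over $\RR^e$.
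\end{lemma}

\begin{proof}
Cut the domain into finitely many semialgebraic pieces such that, on each piece, every coordinate $\Phi_i$ is a root of a polynomial over $\RR[a,u]$ whose leading coefficient does not vanish there. Let $h$ bound the degrees of these polynomials. On a given piece, let $\Lambda(a,u)$ be the product of the leading coefficients. If $\deg f\leq D$, division with remainder gives
\[
\Lambda^{2D}f(\Phi)=\sum_{\alpha\in\{0,\dots,h-1\}^M}r_\alpha(a,u)\,\Phi^\alpha,
\]
where the $r_\alpha$ are polynomials of degree $O_\Phi(D)$.

By the Tarski--Seidenberg theorem, the sign of $\sum_\alpha\rho_\alpha\Phi(a,u)^\alpha$ is determined by the signs of finitely many polynomials in $(\rho,a,u)$ that depend only on $\Phi$. Substitute $\rho_\alpha=r_\alpha(a,u)$ for each piece, and add the polynomials that define the pieces. We find that $\sgn f(\Phi(a,u))$ is determined by the signs of $O_\Phi(1)$ polynomials in $(a,u)$ of degree $O_\Phi(D)$. Now apply Fact~\ref{fact: signs}.
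\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: doubling}]
Separate real and imaginary parts. The complex roots of a polynomial can be listed in lexicographic order, so $p=\Phi(a,u)$ for a semialgebraic function $\Phi$ with parameters from $b$ and $k$. When using Lemma~\ref{lem: pullback} we regard these parameters as further coordinates of $u$.

By Fact~\ref{fact: delta}(4) there is a pseudofinite set $E$ of realisations of $\tp(a,u/C)$ with $\dl(E)=\dl(a/C)+\dl(u/C)$. Let $A$ and $U$ be its projections, and let $Z=\Phi(E)$. By the same fact, $\dl(A)\leq\dl(a/C)$, $\dl(U)\leq\dl(u/C)$, $\dl(Z)\leq\dl(p/C)$, and each coordinate projection of $Z$ has dimension at most $\lambda$.

Apply Lemma~\ref{lem: partition} to $Z$ in each factor of the ultrapower. We obtain $J=N^{o(1)}$ polynomials of degree at most $D=N^{\theta\lambda+o(1)}$, where $o(1)$ denotes an infinitesimal. Let $\tau$ be their sign vector, as a function on $\Phi(A\times U)$. Every fibre of $\tau$ meets $Z$ in a set of dimension at most $(1-\theta/2)\dl(p/C)$.

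We next partition $A$ by random sampling, as in \cite{HW}. Choose $t=\lceil N^{\theta\lambda}\rceil$ points $u_1,\dots,u_t\in U$ uniformly and independently. For $\alpha,\alpha'\in A$ put
\[
w(\alpha)=\big(\tau(\Phi(\alpha,u_i))\big)_{i\leq t},\qquad B(\alpha,\alpha')=\{\upsilon\in U:\tau(\Phi(\alpha,\upsilon))\neq\tau(\Phi(\alpha',\upsilon))\}.
\]
If $|B(\alpha,\alpha')|>3|U|\log(2|A|)/t$, then $w(\alpha)=w(\alpha')$ with probability at most $(2|A|)^{-3}$. So we can fix the $u_i$ in such a way that
\begin{equation}\label{eq: net}
w(\alpha)=w(\alpha')\quad\Longrightarrow\quad\dl(B(\alpha,\alpha'))\leq\dl(u/C)-\theta\lambda.
\end{equation}
Lemma~\ref{lem: pullback} with $e=2d$ gives $\dl(w(A))\leq4d\theta\lambda$.

Let $C'=C\cup\{E,\tau,w\}$. Replace $(a,u)$ by an element of $E$ with $\dl(a,u/C')=\dl(E)$, and $p$ by $\Phi(a,u)$. Then $\dl(a/C'u)=\dl(a/C)$ and $\dl(u/C'a)=\dl(u/C)$. Put $\omega=w(a)$. Choose $a'\equiv_{C'\omega u}a$ with $a'\ind_{C'\omega u}a$, and let $p'=\Phi(a',u)$. By additivity,
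\[
\dl(a'/C'au)=\dl(a/C'\omega u)\geq\dl(a/C)-\dl(\omega/C')=\dl(a/C'\omega)=\dl(a'/C'\omega)\geq\dl(a'/C'a).
\]
This proves (2). It also shows that $a'\ind_{C'a}u$, which proves (1).

Finally, $w(a')=w(a)$. By (1) and \eqref{eq: net} we have $u\notin B(a,a')$. So $p$ and $p'$ are points of $Z$ in the same fibre of $\tau$, and (3) follows.
\end{proof}

\section{Proofs of the Elekes--Szab\'o and Szemer\'edi--Trotter theorems}

\subsection{Bounding the number of parameters}
The following lemma is purely algebraic. It concerns a family of algebraic functions $x\mapsto z$ with parameter $v$, in which the value at one point is determined by the values at some others. The elimination in its proof is Abel's method from web geometry; see~\cite{PP}.

\begin{lemma}\label{lem: Abel}
Let $x_1,\dots,x_m$ be pairwise algebraically independent tuples of transcendence degree $r$. Let $v$ be algebraically independent from $\bar x=(x_1,\dots,x_m)$. For each $i$ let $z_i$ be a tuple of length at most $q$ from $\acl(v,x_i)$. Suppose that $v=\cb(x_m,z_m/v)$ and $z_m\in\acl(\bar x,z_1,\dots,z_{m-1})$. Then $\trd(v)$ is bounded in terms of $m,q,r$.
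\end{lemma}

\begin{proof}
Put $F=\acl(v)$, $L_i=\acl(v,x_i)$ and $L=\acl(v,\bar x)$. The $k$-derivations of $F$ form an $F$-vector space of dimension $\trd(v)$. Each of them extends uniquely to a derivation $\partial$ of $L$ with $\partial\bar x=0$, and $\partial L_i\subseteq L_i$ for all $i$.

The $F$-linear map $\partial\mapsto\partial z_m$ is injective. Indeed, if $\partial z_m=0$, then the ideal of $(x_m,z_m)$ over $F$ is stable under applying $\partial$ to coefficients. By the remark on echelon bases, $\partial$ kills its field of definition. So $\partial v=0$ and $\partial=0$.

Let $\zeta$ be a coordinate of $z_m$. Differentiating its minimal polynomial over $k(\bar x,z_1,\dots,z_{m-1})$ expresses $\partial\zeta$ as a linear combination of the coordinates of $\partial z_1,\dots,\partial z_{m-1}$, with coefficients in $L$ that do not depend on $\partial$. Thus $\partial\zeta$ lies in a fixed space $W=L_m\cap V$, where
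\[
V=\sum_\alpha c_\alpha L_{i(\alpha)},\qquad c_\alpha\in L\setminus\{0\},\quad i(\alpha)<m,
\]
has at most $qm$ summands. It is enough to bound $\dim_FW$.

Let $t_{i,1},\dots,t_{i,r}$ be a transcendence basis of $L_i$ over $F$. Let $\partial_1,\dots,\partial_r$ be the partial derivatives on $L_m$ with respect to $t_{m,1},\dots,t_{m,r}$, and fix $l\leq r$. For $i<m$, the fields $L_i$ and $L_m$ are algebraically independent over $F$. So there is a derivation $\xi_i$ of $L$ which vanishes on $L_i$ and agrees with $\partial_l$ on $L_m$.

Take a summand $cL_i$ of $V$, and apply the operator $f\mapsto\xi_i(f/c)$. It kills $cL_i$. It maps any other summand $c'L_i$ with the same index into $\xi_i(c'/c)L_i$. For $j\neq i$, it maps $c'L_j$ into
\[
\xi_i(c'/c)L_j+\sum_{h=1}^r(c'/c)\,\xi_i(t_{j,h})L_j.
\]
So the number of summands with index $i$ decreases, and the number with any other index is multiplied by at most $r+1$. Removing the indices one at a time, we kill $V$ by a composite of $n\leq n_0(m,q,r)$ such operators.

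On $L_m$ this composite has the form $\sum_{\nu\leq n}b_\nu\partial_l^\nu$, with $b_\nu\in L$ and $b_n\neq0$. Divide by $b_n$ and apply an $L_m$-linear projection $L\to L_m$. We find that the elements of $W$ satisfy a common monic linear differential equation in $\partial_l$, of order at most $n_0$, with coefficients in $L_m$.

This holds for each $l$. By induction on the total order, every partial derivative $\partial^\beta w$ of $w\in W$ is a linear combination of the $\partial^\gamma w$ with all $\gamma_l<n_0$, with coefficients in $L_m$ that do not depend on $w$. The field of constants of $\partial_1,\dots,\partial_r$ in $L_m$ is $F$. So if $w_1,\dots,w_s\in W$ are linearly independent over $F$, the matrix $(\partial^\beta w_j)_{\beta,j}$ has rank $s$, by the Wronskian criterion \cite[Chapter II, Section 1]{Kolchin}. Hence $\dim_FW\leq n_0^r$.
\end{proof}

The next theorem is the main step. The triple $(a,x,y)$ serves only to move $x$ to nearby points.

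\begin{theorem}\label{thm: bounded}
Let $\kappa,\lambda>0$ and $q\in\NN$. Let $a,x,y$ be tuples such that $a$ is $\kappa$-spread, $a\ind x$, $a\ind y$, $x\sim_ay$, and $x$ and $y$ are algebraically independent. Then $\trd(v)$ is bounded over all pairs of tuples $v,z$ satisfying
\begin{enumerate}
\item $v$ is $\kappa$-spread and $v\ind x$;
\item $z\in\acl(x,v)$ has length at most $q$, and $\dl(x,z)\leq\lambda$;
\item $v=\cb(x,z/v)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $d$ be the length of $a$, and fix $0<\theta<1$ with $4d\theta\lambda<\kappa$. Note that $\dl(x)=\dl(x/a)=\dl(y/a)=\dl(y)$.
\medskip

\noindent{\bf Claim.} For every $j\geq0$ there are a parameter set $C$, a tuple $b$ from $C$, and tuples $\tilde v$ and $p=(x_i,z_i)_{1\leq i\leq2^j}$ such that
\begin{enumerate}
\item[(a)] $(x_i,z_i,\tilde v)\equiv(x,z,v)$ and $x_i\sim_bx_1$ for all $i$;
\item[(b)] $\dl(x_1,\tilde v/C)=\dl(x)+\dl(v)$;
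\item[(c)] $\dl(p/C)\leq(2-\theta/2)^j\lambda$;
\item[(d)] the $x_i$ are pairwise algebraically independent.
\end{enumerate}
\medskip

\noindent\emph{Proof of the Claim.} For $j=0$ take $C$ empty, $\tilde v=v$ and $p=(x,z)$. Suppose the claim holds for $j$. Choose $a_1,y_1$ with $(a_1,x_1,y_1)\equiv(a,x,y)$ and $\dl(a_1/Cx_1\tilde v)=\dl(a_1/x_1)=\dl(a)$. Put $u=(y_1,\tilde v)$. By (b),
\[
\dl(a_1,u/C)=\dl(a_1,x_1,\tilde v/C)=\dl(a)+\dl(y)+\dl(v).
\]
Hence $a_1\ind_Cu$, $\dl(a_1/C)=\dl(a)$ and $\dl(u/C)=\dl(x)+\dl(v)$. By (a), the coordinates of $p$ lie in $\acl(b,a_1,u)$ and have dimension at most $\lambda$.

Apply Theorem~\ref{thm: doubling} to $(a_1,u,p)$, obtaining $C'$, $a_1'$ and $p'=(x_i',z_i')_i$. We show that $C'\cup\{a_1,a_1'\}$, $(b,a_1,a_1')$, $\tilde v$ and $(p,p')$ satisfy the claim for $j+1$. Property (a) holds because $(a_1',u,p')\equiv_C(a_1,u,p)$ and $x_1\sim_{a_1}y_1\sim_{a_1'}x_1'$. Properties (b) and (c) follow from parts (1) and (3) of that theorem.

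Part (2) gives $I(a_1';b,a_1,y_1)\leq4d\theta\lambda<\kappa$. So $a_1'$ is algebraically independent from $(b,a_1,y_1)$. Since $x_1'\in\acl(a_1',y_1)$, for every $h$ we have
\[
\trd(x_h'/b,a_1,y_1)=\trd(x_1'/b,a_1,y_1)=\trd(x_1'/y_1)=\trd(x).
\]
Every $x_i$ lies in $\acl(b,a_1,y_1)$, so $x_i$ and $x_h'$ are algebraically independent. Pairs within $p$ or within $p'$ are covered by the inductive hypothesis. This proves (d). \hfill$\bowtie$
\medskip

Choose $j$ with $(2-\theta/2)^j\lambda<\kappa2^j$. This choice does not depend on $v$ or $z$. Write $\bar x=(x_i)_i$ and $\bar z=(z_i)_i$. By (a) and (b) we have $\tilde v\ind\bar x$, so $\tilde v$ and $\bar x$ are algebraically independent. Therefore $I^0(\tilde v;p)=\trd(p)-\trd(p/\tilde v)=\trd(\bar z/\bar x)$. It follows that
\[
\kappa\trd(\bar z/\bar x)\leq I(\tilde v;p)\leq\dl(\tilde v/C)-\dl(\tilde v/Cp)\leq\dl(p/C)<\kappa2^j.
\]
So one of the $2^j$ tuples $z_i$ is algebraic over $\bar x$ and the others. After renumbering, Lemma~\ref{lem: Abel} bounds $\trd(\tilde v)=\trd(v)$.
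\end{proof}

\subsection{Finding the group}
We use Hrushovski's group configuration theorem in its version for homogeneous spaces; see \cite[Chapter 5]{Pillay} or \cite[Section 6]{Bays}.

\begin{fact}\label{fact: configuration}
Let $e_1,e_2,e_3,x_1,x_2,x_3$ be tuples such that, whenever $\{\alpha,\beta,\gamma\}=\{1,2,3\}$,
\[
e_\gamma\in\acl(e_\alpha,e_\beta),\qquad x_\alpha\sim_{e_\gamma}x_\beta,\qquad e_\gamma\sim\cb(x_\alpha,x_\beta/e_\gamma).
\]
Suppose that any three of the six tuples, other than $\{e_1,e_2,e_3\}$ and the triples $\{e_\gamma,x_\alpha,x_\beta\}$, are algebraically independent. Then there is a countable algebraically closed field $k_1\supseteq k$, algebraically independent from the six tuples, over which the following exist: a connected algebraic group $G$ acting faithfully and transitively on a variety $Z$, and generic points $g\in G$ and $z\in Z$ with $e_3\sim_{k_1}g$, $x_1\sim_{k_1}z$ and $x_2\sim_{k_1}gz$.
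\end{fact}

\begin{lemma}\label{lem: transfer}
A family of correspondences over $k$ which is homogeneous over an algebraically closed extension of $k$ is homogeneous over $k$. If an ultraproduct $R$ of complex varieties $R_\nu$ of bounded degree is defined over $k$ and is a (transitive) nilpotent family, then so are almost all $R_\nu$.
\end{lemma}

\begin{proof}
Condition \eqref{eq: homogeneous} is witnessed by $G$, $Z$, the action, and the locus $W$ of $(s,x,y,g,z,gz)$. The requirements on $W$ are that it is irreducible, respects the action, dominates $R$ and $Z$, and that certain of its coordinate projections have equal dimensions. For witnesses of a given complexity and nilpotency class, their existence is a first-order property of the coefficients of $R$ in the language of fields. Now apply model completeness of algebraically closed fields and \L o\'s's theorem.
\end{proof}

The following is a form of \cite[Theorem A.4]{BDZ}; compare also \cite{JZ}. A proof of this exact statement is given in the appendix.

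\begin{theorem}\label{thm: nilpotent}
Let $G$ be a connected algebraic group acting faithfully and transitively on a variety $Z$, all over $k$. Let $g\in G$ and $z\in Z$ be tuples with $g\ind z$ and $g\ind gz$. Suppose that $g$ is wgp, and that $\loc(g)$ contains the identity and generates $G$. Then $G$ is nilpotent.
\end{theorem}

Consider tuples $s,x,y$ such that
\begin{equation}\label{eq: triple}
s\text{ is $\kappa$-spread},\qquad s\ind x,\qquad s\ind y,\qquad x\sim_sy.
\end{equation}
Then $\dl(x)=\dl(y)$, $\trd(x)=\trd(y)$, and $\loc(s,x,y)$ is a family of correspondences. We define the \emph{walk} of $(s,x,y)$ as follows. Put $x_0=x$. For $i\geq1$ choose $(s_i,x_i)$ independent over $x_{i-1}$ from all earlier tuples, with
\[
(s_i,x_{i-1},x_i)\equiv(s,x,y)\ \text{ for odd }i,\qquad(s_i,x_i,x_{i-1})\equiv(s,x,y)\ \text{ for even }i.
\]
Since $s_i\ind x_{i-1}$, each $s_i$ is independent from all earlier tuples. For $i\leq j$ we have $\dl(x_i,s_1,\dots,s_j)=\dl(x_0,s_1,\dots,s_j)=\dl(x)+j\dl(s)$. Thus $(s_1,\dots,s_j)$ is independent from each $x_i$, and it is $\kappa$-spread by Lemma~\ref{lem: spread}(3). In particular all these independences also hold algebraically.

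\begin{theorem}\label{thm: main}
Let $s,x,y$ be tuples such that $s$ is wgp, $s\ind x$, $s\ind y$, $x\sim_sy$ and $\acl(x)\cap\acl(y)=k$. Then $R=\loc(s,x,y)$ is a nilpotent family of correspondences.
\end{theorem}

The last hypothesis is weaker than transitivity. It can always be arranged by adding $\acl(x)\cap\acl(y)$ to the base, in which case the group depends on these parameters.

\begin{proof}
By Lemma~\ref{lem: spread}(2), we have \eqref{eq: triple} for some $\kappa$. Take the walk of $(s,x,y)$, and let $r=\trd(x)$.
\medskip

\noindent{\bf Claim.} If $j-i>r$, then $x_i$ and $x_j$ are algebraically independent.
\medskip

\noindent\emph{Proof of the Claim.} Put $\rho_h=\trd(x_j/x_h)$ for $i\leq h\leq j$. For $h>i$, the tuple $(s_{h+1},\dots,s_j)$ is algebraically independent from $(x_{h-1},x_h)$. So
\[
\rho_h=\trd(x_j/x_{h-1},x_h)\leq\rho_{h-1}\leq r.
\]
As $j-i>r$, we have $\rho_h=\rho_{h-1}$ for some $h$. Then $\cb(x_j/x_{h-1},x_h)$ lies in $\acl(x_{h-1})\cap\acl(x_h)=k$. Hence $\rho_h=r$, and so $\rho_i=r$. \hfill$\bowtie$
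\medskip

Let $F=\acl(s_1,s_2,\dots)$. For $i<j$ put $e_{ij}=\cb(x_i,x_j/F)$ and $D_{ij}=\trd(e_{ij})$. Both $x_i$ and $x_j$ have transcendence degree $r$ over $F$. So $\acl(e_{ij})$ is the smallest algebraically closed field between $k$ and $F$ over which they are interalgebraic. It follows that $e_{ij}\in\acl(s_{i+1},\dots,s_j)$, and that for $i<j<l$ each of $e_{ij},e_{jl},e_{il}$ is algebraic over the other two. Moreover $e_{i,j+1}\sim_{s_{j+1}}e_{ij}$, so
\[
D_{i,j+1}\geq\trd(e_{i,j+1}/s_{j+1})=\trd(e_{ij}/s_{j+1})=D_{ij}.
\]
In the same way $D_{i-1,j}\geq D_{ij}$.

Apply Theorem~\ref{thm: bounded} to the triple $((s_1,\dots,s_{r+1}),x_0,x_{r+1})$, with $\lambda=2\dl(x)+1$. Its conditions hold for $v=e_{0j}$ and $z=x_j$, with the same $\kappa$ for all $j$. So the numbers $D_{0j}$ are bounded, and hence so are all $D_{ij}$.

The integers $\lim_jD_{ij}$ are non-increasing in $i$. Fix an even $i$ at which they have reached their least value $D$. Choose $j>i+r$ with $D_{ij}=D$, and then $l>j+r$ with $D_{jl}=D$. Then also $D_{il}=D$.

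We check that Fact~\ref{fact: configuration} applies to $e_{jl},e_{il},e_{ij},x_i,x_j,x_l$. Only the algebraic independences remain. The tuples $e_{ij}$ and $e_{jl}$ are algebraically independent, so any two of the three $e$'s have joint transcendence degree $2D$. Hence any two $e$'s and any one $x$ are algebraically independent. In particular $e_{jl}$ is algebraically independent from $(e_{ij},x_j)$, so by the claim
\[
\trd(x_l/e_{ij},x_i,x_j)=\trd(x_l/x_j)=r.
\]
This deals with $\{e_{ij},x_i,x_l\}$, $\{e_{ij},x_j,x_l\}$ and $\{x_i,x_j,x_l\}$. The other triples follow by permuting $i,j,l$.

We obtain $k_1,G,Z,g,z$, with $e_{ij}$, $x_i$, $x_j$ interalgebraic over $k_1$ with $g$, $z$, $gz$ respectively. Applying a field automorphism that fixes $k$ and the six tuples, we may assume that $k_1$ is algebraically independent from the whole walk. Let $k_2=\acl(k_1,s_{i+2},\dots,s_j)$. Then $(s_{i+1},x_i,x_{i+1})$ is a generic point of $R$ over $k_2$, the point $z$ is generic in $Z$ over $k_2$, and
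\[
g\in\acl(k_2,s_{i+1}),\qquad z\sim_{k_2}x_i,\qquad gz\sim_{k_2}x_j\sim_{k_2}x_{i+1}.
\]
So $R$ is homogeneous over $k_2$. By Lemma~\ref{lem: transfer} it is homogeneous over $k$.

Now let $G,Z,g,z$ witness \eqref{eq: homogeneous} over $k$ for the original triple $(s,x,y)$. Multiplying $g$ on the left by an element of $G(k)$, we may assume that $\loc(g)$ contains the identity. It then generates a closed connected subgroup $G_1$. If $f\in k(Z)$ is $G_1$-invariant, then $f(z)=f(gz)\in\acl(x)\cap\acl(y)=k$, so $f$ is constant. By Rosenlicht's theorem~\cite{Rosenlicht}, an action with no nonconstant rational invariant has a dense orbit. This orbit of $G_1$ contains $z$, and $G_1$ acts faithfully on it. Replace $G$ by $G_1$ and $Z$ by the orbit.

Since $g\in\acl(s)$, the tuple $g$ is wgp and is independent from $z$ and from $gz$. Theorem~\ref{thm: nilpotent} shows that $G$ is nilpotent.
\end{proof}

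\subsection{Returning to finite sets}

\begin{proof}[Proof of Theorem~\ref{thm: ES}]
Suppose that the theorem fails for some $d$ and $\varepsilon$. For each $\nu\geq1$ take a counterexample with $\eta=1/\nu$ and $D=n_0=\nu$. Let $V$, $A_i$ and $N$ be the ultraproducts of the relations, the sets and the numbers $n$. Put the $A_i$ in the base and the coefficients of $V$ in $k$.

The set $E=V\cap(A_1\times A_2\times A_3)$ has $\dl(E)\geq2$. Choose $\bar a=(a_1,a_2,a_3)\in E$ with $\dl(\bar a)=\dl(E)$. Each $a_i$ has $\dl(a_i)\leq1$ and is algebraic over the other two. So $\dl(\bar a)=2$, $\dl(a_i)=1$, and the $a_i$ are pairwise independent. By Lemma~\ref{lem: spread} we may enlarge $k$, keeping these dimensions, so that $\bar a$ and hence each $a_i$ is wgp. The $a_i$ are then pairwise algebraically independent.

By Theorem~\ref{thm: main}, the variety $R=\loc(\bar a)\subseteq\overline V$ is a transitive nilpotent family for each choice of the parameter. The set $R\cap E$ is definable over the base and contains $\bar a$, so $\dl(R\cap E)\geq2$. By Lemma~\ref{lem: transfer}, almost all of our counterexamples satisfy the conclusion of the theorem. This is a contradiction.
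\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: ST}]
Take an ultraproduct of counterexamples in the same way. Choose $(s,x,y)\in R^\circ\cap(T\times A\times B)$ with $\dl(s,x,y)\geq\dl(T)+1$. On $R^\circ$ the projections to $S\times X$ and $S\times Y$ have finite fibres, so $x\sim_sy$. Hence $\dl(s)=\dl(T)$, $s\ind x$ and $s\ind y$.

By (2), every proper subvariety $W$ of $S$ over $\K$ has $\dl(T\cap W)\leq\dl(T)-\varepsilon$. Therefore $\loc(s/b)=S$ whenever $s\ind b$. In particular $s$ is wgp.

The fibre of $R^\circ$ over $x$ has pure dimension $\dim S$, and its projection to $Y$ is a submersion. Since $\trd(s/x)=\dim S$, the point $(s,y)$ is generic over $x$ in a component of this fibre. So $y$ is generic in $Y$ over $x$. Symmetrically, $x$ is generic in $X$ over $y$. Thus $x$ and $y$ are algebraically independent, and $\loc(s,x,y)=R$. By Theorem~\ref{thm: main} and Lemma~\ref{lem: transfer}, almost all of the given families are nilpotent, a contradiction.
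\end{proof}

\section{Collinear points on arbitrary varieties}

For $a_i\in\PP^d(\K)$ we write $v_i\in\K^{d+1}$ for a representative with one coordinate equal to $1$. If $a_1,a_2,a_3$ are distinct and collinear, then $v_3=c_1v_1+c_2v_2$ with $c_1c_2\neq0$. So every derivation $\partial$ of $\K$ which vanishes on $\acl(a_3)$ satisfies
\begin{equation}\label{eq: derivative}
c_1\partial v_1+c_2\partial v_2\in\langle v_1,v_2\rangle.
\end{equation}
We begin with a version of the classical trisecant lemma.

\begin{lemma}\label{lem: trisecant}
Let $a_1,a_2,a_3$ be distinct, collinear and pairwise algebraically independent points of a projective space, and let $m=\trd(a_1)$. Then they lie in a linear space of dimension at most $m+1$ defined over $k$.
\end{lemma}

\begin{proof}
Let $T_i$ be the span of $v_i$ and all $\partial v_i$, where $\partial$ ranges over the $k$-derivations of $\K$. It is defined over $\acl(a_i)$, and $\dim T_1=m+1$. Since $a_1$ and $a_3$ are algebraically independent, every value of $\partial v_1$ is attained by a derivation that vanishes on $\acl(a_3)$. So \eqref{eq: derivative} gives $T_1\subseteq T_2+\langle v_1\rangle$. Symmetrically $T_2\subseteq T_1+\langle v_2\rangle$, and hence
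\[
W:=T_1+T_2=T_1+\langle v_2\rangle=T_2+\langle v_1\rangle.
\]
A derivation vanishing on $\acl(a_1)$ preserves $T_1$ and sends $v_2$ into $T_2$, so it preserves $W$. By the remark on echelon bases, $W$ is defined over $\acl(a_1)$. In the same way it is defined over $\acl(a_2)$, and therefore over $k$. Finally $\dim W\leq m+2$.
\end{proof}

For the next three lemmas, let $V\subseteq\PP^d$ be an algebraic set over $k$. Let $(a_1,a_2,a_3)$ be a proper triple of $V$ whose points are wgp and pairwise independent, and let $\ell$ be their line. Since $\ell\cap V$ is finite, each point is algebraic over the other two. So the varieties $X_i=\loc(a_i)\subseteq V$ have a common dimension $m$. We assume that $m\geq2$.

The first lemma uses nilpotence through the centre of the group.

\begin{lemma}\label{lem: centre}
There is a derivation $\partial$ of $\K$, vanishing on $\acl(a_3)$, such that $\lambda_i=\PP\langle v_i,\partial v_i\rangle$ is a line and $\partial v_i$ has entries in $\acl(a_i)$ for $i=1,2$. Moreover, one of the following holds:
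\begin{enumerate}
\item $\lambda_1$ and $\lambda_2$ pass through a common $k$-rational point;
\item $X_1=X_2$ is a smooth quadric surface.
\end{enumerate}
\end{lemma}

\begin{proof}
Theorem~\ref{thm: main} gives a connected nilpotent group $G$ acting faithfully and transitively on $Z$, with points $g\in\acl(a_3)$, $z\sim a_1$ and $gz\sim a_2$. As $G$ is nontrivial, its centre has positive dimension. A nonzero $k$-rational element of the Lie algebra of the centre gives a $G$-invariant vector field $\xi$ on $Z$. It is nonzero by faithfulness, and so it vanishes nowhere.

Since $z$ is generic in $Z$ over $a_3$, there is a derivation $\partial$ which vanishes on $\acl(a_3)$ and has $\partial z=\xi(z)$. By invariance, $\partial(gz)=\xi(gz)$. So $\partial$ restricts to nonzero derivations of $\acl(a_1)$ and of $\acl(a_2)$. This proves the first statement. By \eqref{eq: derivative}, the lines $\lambda_1$ and $\lambda_2$ meet.

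Let $\mathcal L_i$ be the locus of $\lambda_i$ over $k$ in the Grassmannian. Its lines cover $X_i$. Since $\lambda_1$ and $\lambda_2$ are algebraically independent, every line of $\mathcal L_1$ meets every line of $\mathcal L_2$.

Suppose that one family, say $\mathcal L_2$, contains two skew lines. Being irreducible, it contains three pairwise skew lines. Either these have at most one common transversal, or their transversals form a ruling of a smooth quadric surface $Q$. The transversals cover $X_1$ and $m\geq2$, so $X_1=Q$ and $\mathcal L_1$ is that ruling. The same argument applied to three lines of $\mathcal L_1$ gives $X_2=Q$.

Otherwise any two lines of $\mathcal L_1\cup\mathcal L_2$ meet. Then they all lie in one plane or all pass through one point. In the first case $X_1$ and $X_2$ equal that plane, which puts $\ell$ inside $V$ and is impossible. In the second case the point is unique, hence $k$-rational.
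\end{proof}

\begin{lemma}\label{lem: linear}
The varieties $X_1,X_2,X_3$ are linear spaces.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $X_3$. We first exclude case (2) of Lemma~\ref{lem: centre}. Suppose that $X_1=X_2=Q$ is a smooth quadric surface, and apply that lemma with $a_2$ and $a_3$ exchanged. If $X_3=Q$, then $\ell$ has three points on $Q$ and so lies in $V$, which is impossible. Otherwise a line tangent to $Q$ at the generic point $a_1$ passes through a $k$-rational point. That point then lies in every tangent plane of $Q$, contrary to smoothness.

So case (1) holds. Let $o\in k^{d+1}$ represent the common point. For $i=1,2$ we have $\partial v_i\in\alpha_io+\langle v_i\rangle$ for some nonzero $\alpha_i\in\acl(a_i)$. If $o\in\langle v_1,v_2\rangle$, then $\ell=\lambda_1$, and $a_2\in\ell\cap V$ is algebraic over $a_1$, which is false. So \eqref{eq: derivative} gives $c_1\alpha_1+c_2\alpha_2=0$. That is, $v_3$ is proportional to $v_1/\alpha_1-v_2/\alpha_2$.

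It follows that
\[
b_1=[1:v_1/\alpha_1],\qquad b_2=[1:v_2/\alpha_2],\qquad b_3=[0:v_3]
\]
are distinct collinear points of $\PP^{d+1}$, and $b_i\sim a_i$. By Lemma~\ref{lem: trisecant} they lie in a linear space over $k$ of dimension at most $m+1$. This space is not contained in the hyperplane at infinity, so it meets that hyperplane in dimension at most $m$. Thus $X_3$ lies in a linear space of dimension at most $m=\dim X_3$, and is equal to it.
\end{proof}

\begin{lemma}\label{lem: pencil}
The union $X_1\cup X_2\cup X_3$ is a pencil triple.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem: trisecant} and~\ref{lem: linear}, the $X_i$ are hyperplanes in a common $\PP^{m+1}$. They are distinct because $\ell\not\subseteq V$. Suppose that they do not belong to a pencil. We then find an affine group, as in the case of three planes in \cite{BDZ,JZ}.

Choose coordinates over $k$ in which $X_1,X_2,X_3$ are the first three coordinate hyperplanes. Write $a_1=[0:1:-u_1:w_1]$ and $a_2=[u_2:0:1:w_2]$, with $u_i\in\K^*$ and $w_i\in\K^{m-1}$. Then
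\[
a_3=[u_1u_2:1:0:w_1+u_1w_2].
\]
So $a_1,a_2,a_3$ are interalgebraic with $h_1,h_2,h_1h_2$, where $h_i=(w_i,u_i)$ is generic in $H=\mathbb G_a^{m-1}\rtimes\mathbb G_m$. Theorem~\ref{thm: nilpotent}, applied to the action of $H$ on itself, shows that $H$ is nilpotent. But $H$ has trivial centre, since $m\geq2$.
\end{proof}

For curves we use the following result of Raz, Sharir and de Zeeuw \cite[Section 6]{RSZ}.

\begin{fact}\label{fact: curves}
Let $X_1,X_2,X_3$ be irreducible complex plane curves of degree at most $D$, not necessarily distinct, and let $A_i\subseteq X_i$ have size at most $n$. Unless $X_1\cup X_2\cup X_3$ is a line or a cubic, $A_1\times A_2\times A_3$ contains $O_D(n^{11/6})$ collinear triples of distinct points.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm: orchard}]
Take an ultraproduct of counterexamples. As in the proof of Theorem~\ref{thm: ES}, we obtain a proper triple $(a_1,a_2,a_3)\in A_1\times A_2\times A_3$ of pairwise independent wgp points with $\dl(a_i)=1$. Their loci $X_i\subseteq V$ have a common dimension $m\geq1$, and the proper triples in $\prod_i(A_i\cap X_i)$ form a set of coarse dimension $2$.

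If $m=1$, the $X_i$ lie in one plane by Lemma~\ref{lem: trisecant}. Their union is not a line, since the triple is proper. So it is a cubic, by Fact~\ref{fact: curves} and \L o\'s's theorem. If $m\geq2$, the union is a pencil triple by Lemma~\ref{lem: pencil}. In both cases almost all of the counterexamples satisfy the conclusion, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: surfaces}]
Call a line \emph{rich} if it contains three or more points of $A$. An irreducible surface with infinitely many lines through a point is a cone with that vertex, and a surface with two vertices is a plane. So on a component of $V$ which is not a plane, every point with at most one exception lies on $O_d(1)$ lines of the component. Such components contain $O_d(n)$ rich lines. We may assume that each plane in $V$ contains fewer than $n^{2-\varepsilon}$ rich lines.

If $\eta<\min(\varepsilon,1)$ and $n$ is large, at least $n^{2-2\eta}$ rich lines are therefore not contained in $V$. Each of them gives a proper triple. By hypothesis $V$ contains no pencil triple. So for small $\eta$, Theorem~\ref{thm: orchard} gives $n^{2-\varepsilon/2}$ proper triples in one plane. A line not contained in $V$ carries at most $d^3$ of them, and the result follows.
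\end{proof}

\appendix
\section{A nilpotence theorem for homogeneous spaces}

We prove Theorem~\ref{thm: nilpotent} by the method of \cite{Bourgain,BDZ,JZ}. The two inputs are Tao's noncommutative Balog--Szemer\'edi--Gowers theorem \cite[Theorems 4.6 and 5.2]{Tao} and the theorem of Breuillard, Green and Tao on linear approximate groups~\cite{BGT}.

\begin{fact}\label{fact: BSG}
Let $P,Q$ be finite subsets of a group, let $E\subseteq P\times Q$, and let $L\geq2$. Suppose that $P$, $Q$ and $\{pq:(p,q)\in E\}$ have size at most $m$, and that $|E|\geq m^2/L$. Then some translate of a finite $L^{O(1)}$-approximate subgroup contains at least $L^{-O(1)}m$ elements of $Q$.
\end{fact}

\begin{fact}\label{fact: BGT}
For $L\geq2$, a finite $L$-approximate subgroup of $\mathrm{GL}_n(\CC)$ is covered by $L^{O_n(1)}$ cosets of a nilpotent subgroup of class at most $n$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm: nilpotent}]
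By Lemma~\ref{lem: spread} we may enlarge $k$ so that $(g,z)$ is $\kappa$-spread for some $\kappa$. Since $g$ is wgp, this does not change $S=\loc(g)$. Let $z_0,g_1,z_1,g_2,\dots$ be the walk of $(g,z,gz)$. For $i<j$ put $\gamma_{ij}=g_j^{\pm1}\cdots g_{i+1}^{\pm1}$, with exponent $+1$ at odd indices and $-1$ at even ones. Then $z_j=\gamma_{ij}z_i$, and $\gamma_{ij}$ is $\kappa$-spread.

The locus of $\gamma_{ij}$ is the closure of an alternating product of $S$ and $S^{-1}$. These irreducible sets increase with $j$, so eventually they are stable under $S$ and $S^{-1}$. Hence $\gamma_{ij}$ is generic in $G$ when $j-i$ is large. For large even $j$ it follows that $z_j=\gamma_{0j}z_0$ is generic in $Z$. As $z_j\equiv z$, the point $z$ is generic in $Z$.

We next bound $\dl(\gamma)$ for $\gamma=\gamma_{0j}$. Let $n=\dim G$, and take realisations $w_1,\dots,w_n$ of $\tp(z_0/\gamma)$ that are independent over $\gamma$. Since $z_0\ind\gamma$, they are independent, and hence they are algebraically independent generic points of $Z$. By faithfulness, a subgroup of positive dimension has an identity component that moves every point generic over its field of definition. So each $w_h$ lowers the dimension of the common stabiliser until it is $0$. Therefore $\gamma$ is algebraic over the points $w_h$ and $\gamma w_h$, and $\dl(\gamma)\leq2n\dl(z)$.

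By independence, $\dl(\gamma_{ij})$ does not decrease when the interval $[i,j]$ grows. So $\beta=\lim_i\lim_j\dl(\gamma_{ij})$ exists and is finite. Given $\eta>0$, choose $i$, then $j$, then $l$ large, so that $\gamma_{ij}$ is generic in $G$ and the dimensions of $\gamma_{ij}$, $\gamma_{jl}$ and $\gamma_{il}=\gamma_{jl}\gamma_{ij}$ are all within $\eta$ of $\beta$.

Since $\gamma_{jl}\ind\gamma_{ij}$, there is a pseudofinite set $E$ of realisations of $\tp(\gamma_{jl},\gamma_{ij})$ with $\dl(E)\geq2\beta-2\eta$. Apply Fact~\ref{fact: BSG} to $E$ and its two projections, with $m=N^{\beta+2\eta}$ and $L=N^{7\eta}$. Then apply Fact~\ref{fact: BGT} to the image of the resulting approximate subgroup under the adjoint representation. We obtain a pseudofinite set $Q$ of realisations of $\tp(\gamma_{ij})$ with $\dl(Q)\geq\beta-O_n(\eta)$, such that $\Ad(Q)$ lies in one coset of a nilpotent subgroup of $\mathrm{GL}_n(\K)$ of class at most $n$.

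If $\eta$ is small in terms of $\kappa$ and $n$, then $Q$ is Zariski dense in $G$ by Lemma~\ref{lem: spread}(4). The Zariski closure of a nilpotent group is nilpotent, so $\Ad(G)$ is nilpotent. In characteristic $0$ the kernel of $\Ad$ is the centre of the connected group $G$. Hence $G$ is nilpotent.
\end{proof}

\end{document}
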